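\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\one}{\mathbf 1}
\newcommand{\cV}{\mathcal V}\newcommand{\cP}{\mathcal P}\newcommand{\cE}{\mathcal E}
\newcommand{\ls}{\lesssim}\newcommand{\eps}{\varepsilon}\newcommand{\ka}{\kappa}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Id}{Id}

\title{The Koch--Brady law for dispersion in a dilute random bed of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
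We prove the Koch--Brady law of mechanical dispersion, $\mathbf D=\Id+\frac34P\,e_1\otimes e_1+o(1)$, for a tracer carried by the Stokes flow through a random bed of fixed spheres whose volume fraction $\phi$ tends to zero. Here $\mathbf D$ is the dispersion tensor, $P$ the P\'eclet number and $e_1$ the direction of the mean flow. So far this law rested on formal averaging. The spheres occupy the sites of a grid independently. The estimate is uniform in the size of the periodic sample, and $P$ may grow like a small power of $1/\phi$. The proof combines an approximation of the flow by screened one-sphere solutions, concentration estimates based on the insertion of a single sphere, and a straightening of the streamlines.
\end{abstract}

\section{Introduction}

A dye that is carried through a porous medium spreads much faster than it would by molecular diffusion alone. Over a wide range of flow rates the longitudinal dispersion coefficient is roughly proportional to the flow rate. In 1985 Koch and Brady \cite{KB85} computed the constant of proportionality from the Stokes equations by formal ensemble averaging. For a dilute random bed of spheres of radius $a$, mean velocity $U$ and molecular diffusivity $D_0$ they found
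\begin{equation}\label{eq:KB}
D_\parallel\approx D_0+\tfrac34\,aU,\qquad D_\perp\approx D_0 .
\end{equation}
The volume fraction does not appear in these formulas. An arbitrarily dilute bed therefore changes the diffusivity by an amount of order one.

Linear dispersion laws are used throughout hydrology and chemical engineering, and \eqref{eq:KB} is the basic case in which such a law has been obtained from first principles. The aim of this article is to prove it. The velocity field is the exact solution of the Stokes equations among the spheres, and nothing is assumed about its statistics.

\subsection{Setting of the problem}

We choose units in which $a=D_0=1$, so that $U$ becomes the P\'eclet number $P>0$. For $L\in4\mathbb N$ let $\T=\R^3/L\Z^3$ and $\Lambda=4\Z^3/L\Z^3$. Let $B_z$ be the closed unit ball around $z\in\Lambda$. A configuration $\eta\in\{0,1\}^\Lambda$ determines the solid, the fluid domain and the solid fraction:
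\[
S=\bigcup_{\eta_z=1}B_z,\qquad \Omega=\T\setminus S,\qquad \phi_L=L^{-3}|S| .
\]
The fluid velocity is $Pu$, where $u$ is periodic and solves
\begin{equation}\label{eq:stokes}
-\Delta u+\nabla p=\text{const},\quad \Div u=0\ \text{ in }\Omega,\qquad u=0\ \text{ in }S,\qquad \fint_\T u=e_1 .
\end{equation}
The constant is an unknown mean pressure drop. The tracer concentration solves $\partial_tc+Pu\cdot\nabla c=\Delta c$ in the periodic extension of $\Omega$, with no flux into the spheres. On large scales it travels with velocity $Pe_1/(1-\phi_L)$ and spreads with a symmetric tensor $\mathbf D$, which is given by the classical cell problem \cite{Bre80,RM86}. For $e\in\R^3$ let $Y-e\cdot x$ be periodic and
\begin{equation}\label{eq:cell}
-\Delta Y+Pu\cdot\nabla Y=\frac{P\,e\cdot e_1}{1-\phi_L}\ \text{ in }\Omega,\qquad \partial_\nu Y=0\ \text{ on }\partial\Omega .
\end{equation}
Then
\begin{equation}\label{eq:D}
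e\cdot\mathbf De=\fint_\Omega|\nabla Y|^2 .
\end{equation}

\subsubsection{Heuristics}

Let each site be occupied independently with a small probability $q$, and set
\[
n=\frac q{64},\qquad \phi=\frac{4\pi}3n,\qquad \ka^2=6\pi n,\qquad N_z=\eta_z-q,\qquad N=\sum_zN_z\delta_z .
\]
A sphere exerts approximately the force $-6\pi u$ on the fluid. After coarse graining, these forces add up to Brinkman's friction $-\ka^2u$ \cite{Bri49}. What remains is the noise $-6\pi Ne_1$. Let $G$ be the operator with symbol $(\Id-k\otimes k/|k|^2)/(|k|^2+\ka^2)$ for $k\ne0$, and $0$ for $k=0$. We expect
\begin{equation}\label{eq:u1}
u-e_1\approx u^1:=-6\pi G(Ne_1).
\end{equation}
This is a sum of Stokeslets which are screened at distance $1/\ka$. Its typical size is $\ka^{1/2}$.

Write $Y=x_1+\chi$ for $e=e_1$, and neglect $(u-e_1)\cdot\nabla\chi$ in \eqref{eq:cell}. This leaves $(-\Delta+P\partial_1)\chi=-Pu^1_1$. With $k_\perp=(k_2,k_3)$ we obtain
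\[
\E|\nabla\chi|^2\approx\frac{36\pi^2nP^2}{(2\pi)^3}\int\frac{|k_\perp|^4}{|k|^4(|k|^2+\ka^2)^2}\,\frac{|k|^2}{|k|^4+P^2k_1^2}\,dk .
\]
For $|k|\sim\ka\ll P$ the last fraction is close to $\pi\delta(k_1)/P$, and the right-hand side tends to $\frac34P$. The transverse components of $u^1$ have a symbol that vanishes at $k_1=0$, so they do not contribute.

This computation has two gaps. First, $\nabla\chi$ is of order one, so the neglected term is as large as the source term. Second, the cell problem feels the velocity through its vector potential, which is of size $\ka^{-1/2}$. It is thus sensitive to errors in \eqref{eq:u1} at arbitrarily long wavelengths.

\section{The main result}

\subsection{Assumptions}

We assume that the $\eta_z$ are independent with $\mathbb P(\eta_z=1)=q$, and that
\begin{equation}\label{eq:ass}
L\ge\phi^{-2},\qquad \phi^{\delta}\le P\le\phi^{-\delta},\qquad\text{where }\delta=\tfrac1{500}.
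\end{equation}
The grid keeps the spheres from touching. Its mesh is much smaller than the typical distance $n^{-1/3}$ between spheres, and on the latter scale the centres converge to a Poisson process as $\phi\to0$. We impose no upper bound on $L$, so the bed may contain arbitrarily large voids and dense clusters.

\subsection{Statement of main result}

\begin{thm}\label{thm:main}
There are constants $\phi_0,C>0$ such that, if $\phi\le\phi_0$ and \eqref{eq:ass} holds, the tensor \eqref{eq:D} satisfies
\[
\E\,\Big|\mathbf D-\Id-\frac34P\,e_1\otimes e_1\Big|\le C\phi^{\delta}.
\]
\end{thm}

\begin{rem}
Since $C$ does not depend on $L$, the volume may be sent to infinity first. For every $P>0$,
\[
\lim_{\phi\to0}\ \limsup_{L\to\infty}\ \E\,\Big|\mathbf D-\Id-\frac34P\,e_1\otimes e_1\Big|=0 .
\]
The theorem also covers $P\to\infty$, where mechanical dispersion dominates molecular diffusion. The exponent $\delta$ is not optimized. Koch and Brady predict further terms, of order $\phi P\log P$ in the longitudinal and $\phi^{1/2}P$ in the transverse direction. These are smaller than our error, and we make no claim about them.
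\end{rem}

\subsection{Prior and related results}

The theory of dispersion begins with Taylor \cite{Tay53}. Saffman \cite{Saf59} obtained an almost linear law for random networks of capillaries. For periodic media the cell problem \eqref{eq:cell} is due to Brenner \cite{Bre80}; see \cite{RM86,AMP10} for its derivation by homogenization. Regular arrays behave differently from random ones: for flow along an axis, dispersion is quadratic in $P$ \cite{KCBB89}.

For prescribed incompressible random fields there are homogenization theorems and variational bounds \cite{AM91,FP96}. The general upper bound is quadratic in $P$ and in the vector potential, and here it would be of order $P^2\phi^{-1/2}$. Kesten and Papanicolaou \cite{KP79} justified the Green--Kubo formula for weak random perturbations of a uniform flow. Their field is a prescribed smooth mixing field, and their result concerns bounded intervals of a rescaled time. It does not give the long-time coefficient.

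On the side of the fluid, Darcy's law has been derived for random media in \cite{BK96,Giu21}. Screening and the method of reflections are studied in \cite{HV18}. The result closest to \eqref{eq:u1} is that of H\"ofer and Jansen \cite{HJ24}. They identify the Gaussian fluctuations around Brinkman's equation for a cloud whose diameter is comparable to the screening length. Among the other classical dilute formulas, Einstein's viscosity law is proved at the level of the velocity field by Niethammer and Schubert \cite{NS20}, and Batchelor's settling speed was recently justified by Duerinckx and Gloria \cite{DG26}. These works do not treat the transport of a tracer. We are not aware of an earlier proof of \eqref{eq:KB}, or of any linear dispersion law for the Stokes flow through a random medium.

\section{Strategy of the proof and preliminaries}

\subsection{Strategy of proof}

Section \ref{sec:flow} justifies \eqref{eq:u1}. It builds on the idea of \cite{NS20}, see also \cite{Hof18}. One regards the flow as an orthogonal projection, compares the abstract one-sphere corrections with explicit ones, and coarse grains their sum into a term of the equation. Stokeslets decay more slowly than the dipoles of \cite{NS20}. We therefore coarse grain first and use one-sphere solutions of Brinkman's equation.

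To control long wavelengths, we apply the approximation to the adjoint problem and insert it into a concentration inequality. This use of concentration and duality, together with a self-improving moment bound, comes from stochastic homogenization \cite{GO11,DG22}.

Section \ref{sec:hom} constructs an approximate solution of \eqref{eq:cell}. We evaluate the solution $x_1+\chi$ of the linearized problem in coordinates that are constant along the approximate streamlines, expanded to second order. This removes the term neglected in the heuristics. The remaining errors have little mass near $k_1=0$ and are removed by integration in $x_1$, as in classical averaging. An energy estimate concludes the proof.

\subsection{Notation}

We write $X\ls X'$ if $X\le CX'$ with $C$ independent of $\phi,L,P,\eta$ and of all test functions. The constant may depend on the exponents $p,j,\eps$ in the statement. The inequality is only claimed for $\ka$ below a threshold that depends on the same exponents. Theorem \ref{thm:main} uses finitely many of them. Note that $q\sim n\sim\phi\sim\ka^2$ and $L\gtrsim\ka^{-4}$.

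The norm of $L^2(\T)$ is $\|\cdot\|$. With $Q_z=z+[-2,2)^3$ we set
\[
\langle f,g\rangle=\int_\T\nabla f:\nabla g,\qquad a_z(f)=\|f\|_{H^1(Q_z)},\qquad \|h\|_*=\sum_{z\in\Lambda}\sup_{Q_z}|h| .
\]
For random variables and random fields, $\|X\|_p=(\E\fint_\T|X|^p)^{1/p}$. Fourier coefficients are $\hat f(k)=\fint_\T fe^{-ik\cdot x}$, and $\mu(D)$ is the multiplier with symbol $\mu$. We call $f$ \emph{band-limited} if $\hat f(k)=0$ for $|k|>1$. For such $f$ the Sobolev embedding gives
\begin{equation}\label{eq:sample}
\sum_z|f(z)|^2\ls\|f\|^2,\qquad\sum_za_z\big(f-f(z)\big)^2\ls\|\nabla f\|^2 .
\end{equation}
We fix an even function $\vartheta\in C_c^\infty((-2,2);[0,1])$ that equals $1$ on $[-1,1]$.

Let $\eta^{z+}$ and $\eta^{z-}$ be the configuration $\eta$ with the site $z$ occupied and empty, respectively. For a function $J$ of $\eta$ put
\[
D_zJ=J(\eta^{z+})-J(\eta^{z-}),\qquad \cV[J]=\sum_z(q+\eta_z)|D_zJ|^2 .
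\]
For $p\ge2$ and deterministic coefficients $c$ we shall use
\begin{align}
\|J-\E J\|_p&\ls\|\cV[J]^{1/2}\|_p,\label{eq:BBLM}\\
\Var J&\le q\sum_z\E\big[(1-\eta_z)|D_zJ|^2\big],\label{eq:ES}\\
\Big\|\sum_zc_zN_z\Big\|_p&\ls\Big(q\sum_z|c_z|^2\Big)^{1/2}+\max_z|c_z|,\label{eq:Ros}\\
\Var\sum_{y,z}c_{yz}N_yN_z&\ls q^2\sum_{y,z}|c_{yz}|^2+q\sum_z|c_{zz}|^2.\label{eq:quad}
\end{align}
The first is \cite[Theorem 2]{BBLM05} for Bernoulli variables. The second is the Efron--Stein inequality, the third follows from Rosenthal's inequality, and the last from orthogonality.

\subsection{Weak formulation of the problem}

Let $H$ be the space of solenoidal fields in $H^1(\T;\R^3)$ and $H_0$ the subspace of fields with mean zero. Set $V=V(\eta)=\{w\in H_0:w=0\text{ on }S\}$. Uniformly in $L$,
\begin{equation}\label{eq:sob}
\|w\|_{L^6}+a_z(w)\ls\|\nabla w\|\qquad\text{if }\textstyle\int w=0 .
\end{equation}
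As in \cite[Section 4]{NS20}, Bogovski\u\i's operator yields a linear map $C_z$ that extends a solenoidal field $f$ on $B_z$ to a solenoidal field with compact support in the interior of $Q_z$. It satisfies $\|C_zf\|_{H^1}\ls\|f\|_{H^1(B_z)}$. The extension has mean zero, like every compactly supported solenoidal field.

The solution of \eqref{eq:stokes} is the unique $u\in e_1+H_0$ that vanishes on $S$ and satisfies $\langle u,w\rangle=0$ for all $w\in V$. It is bounded, so \eqref{eq:cell} has a weak solution, unique up to constants, by the Lax--Milgram theorem. For a bounded force $h$ we define the adjoint field $v=v_h\in V$ by
\begin{equation}\label{eq:adj}
\langle v,w\rangle=\int h\cdot w\qquad\text{for all }w\in V .
\end{equation}

Because of voids, the Poincar\'e inequality on $V$ holds only with a weight. Let $d(x)$ be the distance from $x$ to the nearest occupied site, with $d=L$ if there is none. Set
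\[
\lambda=|\log\ka|^3,\qquad r_0=(\lambda/n)^{1/3},\qquad W=\max\{1,d/r_0\},\qquad W_z=W(z).
\]
On $Q_z$ the weight $W$ is comparable to $W_z$. For $r\ge r_0$ we have $\mathbb P(d(x)>r)\le e^{-cnr^3}$. Hence
\begin{equation}\label{eq:W}
\E W(x)^p\ls1,\qquad \E\big[W(x)^p\one_{W(x)>1}\big]\ls\ka^{20}.
\end{equation}

\begin{lemma}\label{lem:hardy}
Every $f\in H^1(\T)$ with mean zero satisfies
\[
\sum_zW_z^{-4}a_z(f)^2\ls r_0^3\Big(\|\nabla f\|^2+\sum_z\eta_z\|f\|^2_{H^1(B_z)}\Big).
\]
\end{lemma}

\begin{proof}
It suffices to bound $\int W^{-4}|f|^2$. If $S=\emptyset$, then $W=L/r_0$ and the Poincar\'e inequality on $\T$ applies. Otherwise we decompose $\T$ into the Voronoi cells of the occupied sites. Along a ray $z+r\theta$ in the cell of $z$, for $r\ge1$,
\[
|f(z+r\theta)|^2\le2|f(z+\theta)|^2+2\int_1^r|\nabla f(z+t\theta)|^2t^2\,dt .
\]
We integrate this against $\min\{1,(r_0/r)^4\}r^2\,dr\,d\theta$, which has total mass $\ls r_0^3$, and use the trace inequality on $B_z$.
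\end{proof}

\section{The screened Stokeslet approximation}\label{sec:flow}

Throughout this section $h$ is a deterministic bounded vector field, $v=v_h$, and
\[
J=\int h\cdot u .
\]

\subsection{The abstract one-sphere correction}

For a solenoidal field $f$ on $B_z$ let $E_zf$ minimize $\|\nabla w\|$ among all $w\in V(\eta^{z-})$ with $w=f$ on $B_z$. Among these fields it is characterized by being orthogonal to $V(\eta^{z+})$. Comparison with $C_zf$ gives
\begin{equation}\label{eq:E}
\|\nabla E_zf\|\ls\|f\|_{H^1(B_z)}.
\end{equation}
A superscript $\pm$ denotes evaluation at $\eta^{z\pm}$.

\begin{lemma}\label{lem:insert}
\begin{enumerate}
\item[(i)] $D_zu=-E_zu^-$, $D_zv=-E_zv^-$ and $D_zJ=-\langle E_zv^-,E_zu^-\rangle$.
\item[(ii)] If $\eta\le\eta'$ agree outside $I\subset\Lambda$, then $\|\nabla(u(\eta')-u(\eta))\|\ls\sum_{z\in I}a_z(u(\eta'))$.
\item[(iii)] $\|\nabla D_zu\|\ls a_z(u)$. Moreover $\|\nabla D_zv\|\ls a_z(v)$ if $\eta_z=0$, and $\|\nabla D_zv\|\ls\|\nabla v\|_{L^2(Q_z)}+\|h\|_{L^2(Q_z)}$ if $\eta_z=1$.
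\end{enumerate}
\end{lemma}

\begin{proof}
(i) The field $D_zu$ lies in $V^-$, equals $-u^-$ on $B_z$ and is orthogonal to $V^+$. The same holds for $v$. Since $v^+\in V^+$,
\[
D_zJ=\int h\cdot D_zu=\langle v^-,D_zu\rangle=\langle v^--v^+,D_zu\rangle .
\]

(ii) We may assume that $\eta$ and $\eta'$ differ at every site of $I$. The field $Z=u(\eta')-u(\eta)$ lies in $V(\eta)$, and $Z-\sum_IC_zZ$ lies in $V(\eta')$. Hence $\|\nabla Z\|^2=\sum_I\langle u(\eta'),C_zZ\rangle$, and \eqref{eq:sob} gives the claim.

(iii) For $\eta_z=0$ use (i) and \eqref{eq:E}. For $\eta_z=1$ the bound on $D_zu$ is a case of (ii). With $Z=D_zv$ the argument of (ii) gives $\|\nabla Z\|^2=\langle v^+,C_zZ\rangle-\int h\cdot C_zZ$, which implies the last bound.
\end{proof}

We compare $E_z$ with Stokes' solution. Let $\sigma_z$ be the uniform probability measure on $\partial B_z$. Let $\gamma(r)=\frac12$ for $r\le1$ and $\gamma(r)=\frac3{4r}-\frac1{4r^3}$ for $r\ge1$. For $\xi\in\R^3$ the field $\curl(\gamma(|x|)\,\xi\times x)$ equals $\xi$ on $B_0$ and solves the Stokes equations in $\R^3$ with force $6\pi\xi\sigma_0$. For $2\le R\le L/8$ we use its truncation
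\[
\Phi_R\xi=\curl\big(\vartheta(|x|/R)\,\gamma(|x|)\,\xi\times x\big)\in H_0 .
\]
Truncating the pressure in the same way, we find
\begin{equation}\label{eq:Phi}
\langle\Phi_R\xi,w\rangle=6\pi\xi\cdot\sigma_0(w)+\int F_R\xi\cdot w\quad\text{for all }w\in H_0,\qquad |F_R|\ls R^{-3}\one_{R\le|x|\le2R}.
\end{equation}
Let $d_z$ be the distance from $z$ to the nearest other occupied site, with $d_z=L$ if there is none. Since $\mathbb P(d_z\le r)\ls nr^3$ for $r<L$, we have $\E d_z^{-2}\ls\ka^{4/3}$.

\begin{lemma}\label{lem:cap}
For $\xi,\xi'\in\R^3$ we have $|\langle E_z\xi,E_z\xi'\rangle-6\pi\xi\cdot\xi'|\ls|\xi||\xi'|/d_z$.
\end{lemma}

\begin{proof}
By polarization, translation and \eqref{eq:E} we may take $\xi=\xi'$, $|\xi|=1$, $z=0$ and $d_0\ge16$. For $R=d_0/8$ the field $Z=\Phi_R\xi-E_0\xi$ lies in $V^+$, so it is orthogonal to $E_0\xi$. By \eqref{eq:Phi} and \eqref{eq:sob},
\[
\|\nabla Z\|^2=\langle\Phi_R\xi,Z\rangle=\int F_R\xi\cdot Z\ls R^{-1/2}\|\nabla Z\| .
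\]
Therefore $\|\nabla E_0\xi\|^2=\|\nabla\Phi_R\xi\|^2-\|\nabla Z\|^2=6\pi+O(1/R)$, again by \eqref{eq:Phi}.
\end{proof}

\subsection{Moment bounds}

Write $\cV=\cV[J]$. With the convention $0/0=0$ set
\[
\omega_z=W_z^4a_z(u)^2,\qquad T=\sum_z(q+\eta_z)\,\omega_z^{-1}|D_zJ|^2,\qquad \varrho=1+\|h\|_*^{-1}\int|h|W^4 .
\]
By \eqref{eq:W} and Minkowski's inequality, $\|\varrho\|_p\ls1$ for every $p$.

\begin{lemma}\label{lem:sums}
For $j\ge1$,
\begin{gather}
T\ls\lambda\min\big\{\|h\|_{L^{6/5}}^2,\ r_0^3\|W^2h\|^2\big\}+\|h\|^2,\label{eq:T}\\
\cV^j\le2\,T^{j-1}\sum_z\omega_z^{j-1}|D_zJ|^2,\label{eq:jensen}\\
\E\Big[\varrho^{-1}\sum_z\omega_z^{j-1}|D_zJ|^2\Big]\ls r_0^3\,\|h\|_*^2\ \E\omega_0^j .\label{eq:transport}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{lem:insert} gives $\omega_z^{-1}|D_zJ|^2\ls W_z^{-4}\|\nabla D_zv\|^2$. By the same lemma and Lemma \ref{lem:hardy}, the empty sites contribute $\ls qr_0^3\|\nabla v\|^2\ls\lambda\|\nabla v\|^2$ to $T$. The occupied sites contribute $\ls\|\nabla v\|^2+\|h\|^2$. Estimating $\|\nabla v\|^2=\int h\cdot v$ by \eqref{eq:sob} or by Lemma \ref{lem:hardy} proves \eqref{eq:T}. Inequality \eqref{eq:jensen} is Jensen's inequality for the weights $(q+\eta_z)\omega_z^{-1}|D_zJ|^2$.

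For $x\in\Lambda$ let $h_x=h(\cdot-x)$, and let $\varrho_x$ be the quantity $\varrho$ for $h_x$. By translation invariance, the left-hand side of \eqref{eq:transport} equals
\[
\E\Big[\omega_0^{j-1}\sum_x\varrho_x^{-1}\Big|\int h_x\cdot D_0u\Big|^2\Big].
\]
By Cauchy--Schwarz, the term with index $x$ is at most $\|h\|_*\int|h_x|W^{-4}|D_0u|^2$. Also $\sum_x|h_x|\le\|h\|_*$. The field $D_0u$ vanishes on all spheres except possibly $B_0$. So Lemma \ref{lem:hardy}, \eqref{eq:sob} and Lemma \ref{lem:insert}(iii) give $\int W^{-4}|D_0u|^2\ls r_0^3\omega_0$.
\end{proof}

Let $M_p=\|a_0(u)\|_p$. It is finite because there are finitely many configurations. The next lemma shows that neither close neighbours nor voids carry much of this moment.

\begin{lemma}\label{lem:rare}
For $p\ge2$, $j\ge0$ and $y\in\Lambda$,
\[
\E\big[\eta_y\,a_0(u)^p\big]\ls qM_p^p,\qquad\E\big[W_0^j\,a_0(u)^p\big]\ls M_p^p .
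\]
\end{lemma}

\begin{proof}
By \eqref{eq:sob} and Lemma \ref{lem:insert}(iii), $a_0(u(\eta^{y+}))\ls a_0(u(\eta^{y-}))+a_y(u(\eta^{y-}))$. Since $\mathbb P(\eta_y=0)\ge\frac12$, the right-hand side has $p$-th moment $\ls M_p^p$. This proves the first bound.

For $r_0\le r<L$ let $\eta'$ arise from $\eta$ by resampling the sites with $|z|\le r$. Then $\eta'$ has the law of $\eta$ and is independent of the event $\{d(0)>r\}$. On this event $\eta\le\eta'$, so Lemma \ref{lem:insert}(ii) gives $a_0(u(\eta))\ls\sum_{|z|\le r}a_z(u(\eta'))$. Hence
\[
\E\big[a_0(u)^p\one_{d(0)>r}\big]\ls r^{3p}e^{-cnr^3}M_p^p .
\]
We multiply by $(2r/r_0)^j$ and sum over $r=r_0,2r_0,4r_0,\dots$. The sum is bounded because $nr_0^3=|\log\ka|^3$.
\end{proof}

\begin{prop}\label{prop:mom}
For every $j\ge1$ we have $\E\omega_0^j\ls1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rare} it suffices to show $M_p\ls1$ for $p\ge20$. Let $R=\ka^{-1/2}$, so that $2R\le r_0$.

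\textbf{Part 1: Reduction to averages.} Choose a radial $\theta\in C_c^\infty(\{|x|<1\})$ with $\int\theta=1$ and $\int|x|^2\theta=0$, and set $\theta_R=R^{-3}\theta(\cdot/R)$. Convolution with $\theta_R$ reproduces biharmonic functions, and $u$ is biharmonic in $\Omega$. If $d(0)>2R$, it follows that $u=\theta_R*u$ on $Q_0$. By Lemma \ref{lem:rare} the complementary event contributes $\ls qR^3M_p^p\ls\ka^{1/2}M_p^p$ to $M_p^p$, and this can be absorbed. Thus $M_p\ls\sup\|J\|_p$, where the supremum runs over all $h$ supported in $\{|x|\le2R\}$ with $|h|+R|\nabla h|\le R^{-3}$.

\textbf{Part 2: The mean.} The field $\E u$ is $4\Z^3$-periodic with mean $e_1$. Therefore $|\E J|\ls1+R^{-1}M_p$.

\textbf{Part 3: The fluctuation.} Let $J^+=J(\eta^{0+})$. By \eqref{eq:sob},
\[
|J-J^+|\ls\|h\|_{L^{6/5}}\|\nabla D_0u\|\ls R^{-1/2}a_0(u).
\]
If $\eta_0=1$, then $W=1$ on the support of $h$, and so $\varrho\ls1$. Moreover $\|h\|_*\ls1$, and $T\ls\lambda/R$ by \eqref{eq:T}. We apply \eqref{eq:BBLM} to $J^+$, and then Lemmas \ref{lem:sums} and \ref{lem:rare} with $j=p/2$:
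\[
\|J^+-\E J^+\|_p^p\ls q^{-1}\E\big[\eta_0\cV^{p/2}\big]\ls q^{-1}r_0^3(\lambda/R)^{p/2-1}M_p^p\ls\lambda^{p/2}\ka^{(p-18)/4}M_p^p .
\]
Altogether $M_p\le C+o(1)M_p$ as $\ka\to0$, uniformly in $L$.
\end{proof}

\begin{cor}\label{cor:fluct}
Let $\Theta\ge\max\{\ka^{-1},\|h\|_*\}$. For $p\ge2$ and $\eps>0$,
\[
\|J-\E J\|_p\ls\|\cV^{1/2}\|_p\ls\Theta^\eps\Big(\min\{\|h\|_{L^{6/5}},\ka^{-1}\|h\|\}+\|h\|+\Theta^{-1}\Big).
\]
\end{cor}

\begin{proof}
Call the last bracket $\tau$. By \eqref{eq:T} and \eqref{eq:W}, $\|T\|_{2p}\ls\lambda^2\tau^2$. Let $j\ge p$ and let $X$ be the random variable inside the expectation in \eqref{eq:transport}. Then $\E X\ls\Theta^5$ by Proposition \ref{prop:mom}. By \eqref{eq:jensen}, $\cV\ls T^{1-1/j}(\varrho X)^{1/j}$. H\"older's inequality gives $\|\cV\|_{p/2}\ls(\lambda^2\tau^2)^{1-1/j}\Theta^{5/j}$. Since $\tau\ge\Theta^{-1}$, the claim follows for large $j$.
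\end{proof}

\subsection{The explicit approximation}

The screened one-sphere solution is the matrix field $U_z=6\pi G\sigma_z$. It satisfies
\begin{equation}\label{eq:U}
\|U_z\|_{H^1(\T)}^2\ls\ka^{-1},\qquad\|U_z-\Id\|^2_{H^1(B_z)}\ls\ka .
\end{equation}
The first bound follows from Plancherel's formula, as $\int e^{-ik\cdot x}d\sigma_0=\sin|k|/|k|$. For the second, test the equations for $U_0\xi$ and $\Phi_R\xi$ with their difference, where $R=1/\ka$. This gives $\|\nabla(U_0-\Phi_R)\|\ls\|F_R\|_{L^{6/5}}+\ka^2\|\Phi_R\|_{L^{6/5}}\ls\ka^{1/2}$, and \eqref{eq:sob} applies.

The following lemma compares the flow in the bed with a solution $\bar v$ of Brinkman's equation. We write $\cE(\bar v)=\ka\|\bar v\|^2+\|\nabla\bar v\|^2$.

\begin{lemma}\label{lem:explicit}
Let $\bar v\in H$ be deterministic and band-limited. Let $v\in\bar v+H_0$ vanish on $S$ and satisfy $\langle v,w\rangle=\langle\bar v,w\rangle+\ka^2\int\bar v\cdot w$ for all $w\in V$. Then
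\[
\E\sum_zW_z^{-4}a_z\big(v-\bar v(z)\big)^2\ls\lambda^2\cE(\bar v).
\]
\end{lemma}

\begin{proof}
Put $v^1=-\sum_zN_zU_z\bar v(z)$ and $\tilde v=\bar v+v^1$, and abbreviate $\cE=\cE(\bar v)$.

\textbf{Part 1: Size of the correction.} By independence, \eqref{eq:U} and \eqref{eq:sample},
\[
\E\|v^1\|^2_{H^1}\ls q\ka^{-1}\|\bar v\|^2\ls\cE .
\]
Inequality \eqref{eq:Ros} gives the crude bound $\int(\E|v^1(x)|^4)^{1/2}dx\ls\ka^{-1}\|\bar v\|^2$. Splitting according to whether $W=1$ or $W>1$ and using \eqref{eq:W}, we also obtain $\E\|W^2v^1\|^2\ls\cE$.

\textbf{Part 2: Error on the spheres.} If $\eta_z=1$, then
\[
\tilde v=\big(\bar v-\bar v(z)\big)+\big(\Id-(1-q)U_z\big)\bar v(z)-\sum_{y\ne z}N_yU_y\bar v(y),
\]
and the last sum is independent of $\eta_z$. By \eqref{eq:U} and \eqref{eq:sample}, the field $v^2=\sum_z\eta_zC_z\tilde v$ therefore satisfies
\[
\E\|v^2\|_{H^1}^2\ls q\big(\|\nabla\bar v\|^2+\ka\|\bar v\|^2+q\ka^{-1}\|\bar v\|^2\big)\ls\ka^2\cE .
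\]

\textbf{Part 3: Coarse graining.} Let $w\in V$. Then $\eta_z\sigma_z(w)=0$ for all $z$. Since $6\pi q=\ka^2|Q_z|$, the equation for $U_z$ gives
\[
\langle v-\tilde v,w\rangle=\ka^2\int v^1\cdot w+\ka^2\sum_z\int_{Q_z}\Big(\big(\bar v-\bar v(z)\big)\cdot w+\bar v(z)\cdot\big(w-\sigma_z(w)\big)\Big).
\]
We use Lemma \ref{lem:hardy} for the first two terms and the Poincar\'e inequality in $Q_z$ for the third. The right-hand side is then at most $X\|\nabla w\|$, with a random variable $X$ that satisfies $\E X^2\ls\ka^4r_0^3\cE\ls\lambda\ka^2\cE$ by Part 1. The field $Z=v-\tilde v+v^2$ belongs to $V$. Choosing $w=Z$ yields $\E\|\nabla Z\|^2\ls\lambda\ka^2\cE$.

Finally $v-\bar v(z)=(\bar v-\bar v(z))+v^1-v^2+Z$. We apply Lemma \ref{lem:hardy} to $Z$, and \eqref{eq:sample} and Parts 1 and 2 to the other terms.
\end{proof}

For $\bar v=e_1$ we have $v=u$. Translation invariance gives $\E[W_0^{-4}a_0(u-e_1)^2]\ls\lambda^2\ka$. By \eqref{eq:W} and Proposition \ref{prop:mom} the weight can be removed:
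\begin{equation}\label{eq:uL2}
\E\,a_0(u-e_1)^2\ls\lambda^2\ka .
\end{equation}
We can now give a precise form of \eqref{eq:u1}.

\begin{prop}\label{prop:var}
Let $h$ be band-limited, $\bar v=Gh$ and $\Theta\ge\max\{\ka^{-1},\|h\|_*\}$. For every $\eps>0$,
\[
\Var\int h\cdot(u-u^1)\ls\Theta^\eps\ka^2\cE(\bar v)+\Theta^{-2}.
\]
\end{prop}

\begin{proof}
The random variable in question is $J'=J+6\pi\sum_zN_z\bar v(z)\cdot e_1$. We use \eqref{eq:ES}. If $\eta_z=0$, Lemmas \ref{lem:insert}(i) and \ref{lem:cap} give
\[
|D_zJ'|=\big|\langle E_zv,E_zu\rangle-6\pi\bar v(z)\cdot e_1\big|\ls a_z\big(v-\bar v(z)\big)a_z(u)+|\bar v(z)|\big(a_z(u-e_1)+d_z^{-1}\big).
\]
Let $t=\Theta^{\eps/2}$. Lemma \ref{lem:explicit} applies to $v=v_h$. Together with \eqref{eq:uL2} it shows that the sites with $\omega_z\le t$ contribute $\ls qt\lambda^2\cE(\bar v)$ to \eqref{eq:ES}.

At the other sites we use $|D_zJ'|\ls|D_zJ|+|\bar v(z)|$. Since $\mathbb P(\omega_z>t)\ls\ka$ by Proposition \ref{prop:mom}, the second term contributes $\ls q\cE(\bar v)$. For the first, we have $\|\cV\|_2\ls\Theta^3$ by Corollary \ref{cor:fluct}. With \eqref{eq:transport} this gives, for every $j\ge1$,
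\[
q\,\E\sum_z\one_{\omega_z>t}|D_zJ|^2\le\E[\one_{\varrho>t}\cV]+t^{1-j}\,\E\Big[\varrho^{-1}\sum_z\omega_z^j|D_zJ|^2\Big]\ls t^{-j}\Theta^3+t^{1-j}\Theta^5 .
\]
For large $j$ the right-hand side is $\ls\Theta^{-2}$.
\end{proof}

\subsection{Estimates for the vector potential}

We write $X=O_\infty(b)$ if $\|X\|_p\ls\ka^{-\eps}b$ for all $p<\infty$ and $\eps>0$. We write $X=O_2(b)$ if for each $\eps>0$ this holds for some $p=p(\eps)>2$. H\"older's inequality gives
\[
O_\infty(b)\,O_\infty(b')=O_\infty(bb'),\qquad O_\infty(b)\,O_2(b')=O_2(bb').
\]
By interpolation, if $X=O_\infty(\ka^{-1})$ and $\|X\|_2\ls\ka^{c-\eps}$ for all $\eps>0$, then $X=O_2(\ka^c)$.

For dyadic $s\le\frac12$ let $\cP_s=\vartheta(|D|/s)-\vartheta(2|D|/s)$. This operator vanishes unless $s\gtrsim1/L$. If $\mu$ is supported in $\{|k|\le2s\}$ with $s\gtrsim1/L$, then \eqref{eq:Ros}, \eqref{eq:sample} and Bernstein's inequality give
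\begin{equation}\label{eq:lin}
\|\mu(D)N\|_p\ls(\ka+s^{3/2})\Big(L^{-3}\sum_k|\mu(k)|^2\Big)^{1/2}.
\end{equation}
For $p=2$ the term $s^{3/2}$ can be omitted.

Let $s_0$ be the dyadic number in $(\frac12\ka^{5/8},\ka^{5/8}]$. We define
\[
A=\curl(-\Delta)^{-1}(u-e_1),\qquad A^1=\curl(-\Delta)^{-1}u^1,\qquad A^1_0=\vartheta(|D|/s_0)A^1,
\]
and a real field $\psi=(0,\psi_2,\psi_3)$ by
\[
\hat\psi(k)=-6\pi i\,\frac{\vartheta(|k|/s_0)\,(0,k_2,k_3)}{|k|^2(|k|^2+\ka^2)}\,\hat N(k)\quad(k\neq0),\qquad\hat\psi(0)=0 .
\]
Then $\curl A=u-e_1$, and a comparison of symbols shows that
\begin{equation}\label{eq:clebsch}
\curl A^1_0=\partial_1\psi-(\Div\psi)e_1 .
\end{equation}
So $\psi$ is the transverse displacement of the streamlines to first order. From \eqref{eq:lin},
\begin{equation}\label{eq:psis}
\|\nabla^j\cP_s\psi\|_p+\|\nabla^j\cP_sA^1\|_p\ls(\ka+s^{3/2})\frac{s^{j+1/2}}{s^2+\ka^2}.
\end{equation}
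Summing over $s\le2s_0$ yields
\begin{equation}\label{eq:psi}
\psi,\,A_0^1=O_\infty(\ka^{-1/2}),\qquad\nabla\psi=O_\infty(\ka^{1/2}),\qquad\nabla^2\psi=O_\infty(\ka^{5/4}).
\end{equation}

Finally let $K=\ka^{-1/16}$. We split a random field $X$ into a constant and the two parts
\[
X^\sharp=\vartheta\Big(\frac{|D|}{K\ka}\Big)\Big(1-\vartheta\Big(\frac{K^3D_1}{\ka}\Big)\Big)X,\qquad X^\flat=X-X^\sharp-\E\fint X .
\]
The part $X^\sharp$ is smooth and can be integrated in $x_1$. The kernel of $\partial_1^{-1}(1-\vartheta(D_1/b))$ has mass $\ls1/b$, and that of $\nabla^j\vartheta(|D|/b)$ has mass $\ls b^j$. Hence
\begin{equation}\label{eq:sharp}
\|X^\sharp\|_p\ls\|X\|_p,\qquad\|\partial_1^{-1}\nabla X^\sharp\|_p\ls K^4\|X\|_p,\qquad\|\partial_1^{-1}\nabla^2X^\sharp\|_p\ls\ka K^5\|X\|_p .
\end{equation}

\begin{prop}\label{prop:A}
We have $A=O_\infty(\ka^{-1/2})$, $A-A^1_0=O_2(1)$ and $(A-A_0^1)^\flat=O_2(\ka^{1/16})$.
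\end{prop}

\begin{proof}
\textbf{Part 1: High frequencies.} Let $A^{\rm h}=(1-\vartheta(2|D|))A$. This is the convolution of $u$ with a rapidly decaying kernel whose singularity $|x|^{-2}$ lies in $L^{6/5}_{\rm loc}$. Hence $A^{\rm h}=O_\infty(1)$ by Proposition \ref{prop:mom}. Also $\|A^{\rm h}\|_2\ls\lambda\ka^{1/2}$ by \eqref{eq:uL2}.

\textbf{Part 2: Moments.} Each component of $\cP_sA(x)$ has the form $\int h\cdot u$ with a band-limited $h$ that satisfies
\[
\|h\|_*\ls s^{-1},\qquad\|h\|_{L^{6/5}}\ls s^{-1/2},\qquad\|h\|\ls s^{1/2}.
\]
Its expectation vanishes, because the frequencies of $\E u$ lie in $\frac\pi2\Z^3$. We take $\Theta\sim(\ka s)^{-1}$. Corollary \ref{cor:fluct} gives $\|\cP_sA\|_p\ls(\ka s)^{-\eps}\min\{s^{-1/2},\ka^{-1}s^{1/2}\}$. Summing over $s$ proves the first claim.

\textbf{Part 3: The error.} For the same $h$ we have $\|Gh\|\ls\|h\|/(s^2+\ka^2)$. Proposition \ref{prop:var} yields
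\begin{equation}\label{eq:Aerr}
\|\cP_s(A-A^1)\|_2\ls(\ka s)^{-\eps}\,\frac{\ka(\ka^{1/2}+s)\,s^{1/2}}{s^2+\ka^2}+\ka s .
\end{equation}
The sum of the right-hand side over all $s$ is $\ls\ka^{-3\eps}$. Its sum over $s\ge K\ka/4$ is $\ls\ka^{-3\eps}K^{-3/2}$.

For $s<K\ka/4$ the operation $\flat$ acts on $\cP_s(A-A^1)$ as $\vartheta(K^3D_1/\ka)$. Applying this multiplier to $h$ changes $\|h\|_*$ at most by a constant factor. By Plancherel's formula, it improves the bound on $\|h\|$ to $\min\{s,\ka K^{-3}\}^{1/2}$, and this quantity replaces $s^{1/2}$ in \eqref{eq:Aerr}. The sum over these $s$ is again $\ls\ka^{-3\eps}K^{-3/2}$.

Now
\[
A-A^1_0=\sum_s\cP_s(A-A^1)+\sum_{s>s_0}\cP_sA^1+A^{\rm h}.
\]
By \eqref{eq:lin} with $p=2$, the middle sum has norm $\ls\ka s_0^{-3/2}\ls\ka^{1/16}$. Since $K^{-3/2}\le\ka^{1/16}$, the last two claims hold for $\|\cdot\|_2$, up to factors $\ka^{-\eps}$. Interpolation with Part 2 and \eqref{eq:psi} completes the proof.
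\end{proof}

\section{Homogenization}\label{sec:hom}

We fix a unit vector $e$ and set $\alpha=e\cdot e_1$ and $\Pi=P+1/P$.

\subsection{From the flow field to an approximate cell solution}

Let $\chi$ be the periodic solution with mean zero of
\begin{equation}\label{eq:chi}
(-\Delta+P\partial_1)\chi=P\Div\psi .
\end{equation}

\begin{lemma}\label{lem:chi}
We have
\begin{gather*}
\nabla\chi=O_\infty(\Pi),\qquad\nabla^2\chi=O_\infty(\Pi\ka^{15/16}),\qquad\nabla^3\chi=O_\infty(\Pi\ka^{25/16}),\\
\partial_1\chi=O_\infty(\Pi^2\ka^{1/2}),\qquad\nabla\partial_1\chi=O_\infty(\Pi^2\ka^{5/4}).
\end{gather*}
\end{lemma}

\begin{proof}
Summing first over $k_1$, we find $L^{-3}\sum_{|k|\le2s}(s^4+P^2k_1^2)^{-1}\ls P^{-1}+(Ls^2)^{-1}$. So \eqref{eq:lin} gives
\begin{equation}\label{eq:chis}
\|\nabla^j\cP_s\chi\|_p\ls\Pi\,(\ka+s^{3/2})\frac{s^j}{s^2+\ka^2}\Big(1+\frac1{sL^{1/2}}\Big).
\end{equation}
The last factor is bounded for $s\ge\ka^2$. For $s<\ka^2$ its second term contributes in total $\ls\Pi\ka^{2j-3}L^{-1/2}\log L\ls\Pi\ka^{2j-1-\eps}$. Summation over $s\le2s_0$ proves the first three bounds. The other two follow from $\partial_1\chi=\Div\psi+P^{-1}\Delta\chi$ and \eqref{eq:psi}.
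\end{proof}

\beg{lemma}\label{lem:quad}
Every component $q_*$ of $\psi\otimes\nabla\psi$ satisfies $q_*=O_\infty(1)$ and $q_*^\flat=O_2(\ka^{1/32})$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:psi}. By interpolation it remains to prove $\|q_*^\flat\|_2\ls K^{-1/2}$.

Let $\psi_>=\sum_{s\ge K\ka/4}\cP_s\psi$. By \eqref{eq:psis}, $\|\psi_>\|_4\ls\ka^{-1/2}K^{-1/2}$ and $\|\nabla\psi_>\|_4\ls\ka^{1/2}K^{-1/2}$. The multiplier $1-\vartheta(|D|/(K\ka))$ annihilates $(\psi-\psi_>)\otimes\nabla(\psi-\psi_>)$. Applied to $q_*$ it therefore gives a field of norm $\ls K^{-1/2}$.

The expectation of $q_*$ is constant, being $4\Z^3$-periodic and band-limited. So it remains to sum $\Var\hat q_*(k)$ over $|k|\le2K\ka$, $|k_1|\le2\ka K^{-3}$. There are $\ls L^3\ka^3K^{-1}$ such frequencies.

Write the two factors of $q_*$ as $\sum_zN_z\mu_i(\cdot-z)$, $i=1,2$. Then $\|\mu_1\|^2\ls\ka^{-3}$, $\|\mu_2\|^2\ls\ka^{-1}$, and convolution with $\mu_2$ has norm $\ls\ka^{-2}$ on $L^2(\T)$. We have $\hat q_*(k)=\sum c_{yz}N_yN_z$ with
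\[
c_{yz}=L^{-3}\int\mu_1(x-y)\mu_2(x-z)e^{-ik\cdot x}\,dx .
\]
Thus $|c_{zz}|\ls L^{-3}\ka^{-2}$, and $\sum_z|c_{yz}|^2\ls L^{-6}\ka^{-7}$ by \eqref{eq:sample}. Now \eqref{eq:quad} gives $\Var\hat q_*(k)\ls L^{-3}\ka^{-3}$.
\end{proof}

Let $f_0=e\cdot x+\alpha\chi$.

\begin{prop}\label{prop:app}
There are a function $f$ with $f-f_0$ periodic and a periodic field $r$ such that
\begin{equation}\label{eq:app}
-\Delta f+Pu\cdot\nabla f=P\alpha+\Div r\quad\text{in }\T,\qquad\|\nabla(f-f_0)\|_2+\|r\|_2\ls\Pi^3\ka^{1/33}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Part 1: Straightening the streamlines.} For $t\in\R$ let
\[
u_t=\nabla(x_2-t\psi_2)\times\nabla(x_3-t\psi_3)=e_1+t\curl A_0^1+t^2\,\nabla\psi_2\times\nabla\psi_3 ,
\]
where the second equality is \eqref{eq:clebsch}. Put
\[
g=\partial_1f_0=\alpha(1+\partial_1\chi),\qquad m=\tfrac12\big(\psi\Div\psi-(\psi\cdot\nabla)\psi\big).
\]
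Since $\psi_1=0$, the map $x\mapsto x-t\psi(x)$ has Jacobian $1-t\Div\psi+t^2\Div m$. The chain rule gives
\[
u_t\cdot\nabla\big[f_0(x-t\psi)\big]=(1-t\Div\psi+t^2\Div m)\,g(x-t\psi).
\]
The first two Taylor coefficients of $f_0(x-t\psi)$ after the constant one are
\[
f_1=-\psi\cdot\nabla f_0,\qquad f_2=\tfrac12\,\psi\otimes\psi:\nabla^2f_0 .
\]
Comparing the coefficients of $t$ and $t^2$, we obtain
\begin{align}
\partial_1f_1+\curl A^1_0\cdot\nabla f_0&=-\Div(\psi g),\label{eq:t1}\\
\partial_1f_2+\curl A^1_0\cdot\nabla f_1+(\nabla\psi_2\times\nabla\psi_3)\cdot\nabla f_0&=\Div\big(mg+\tfrac12\psi\,(\psi\cdot\nabla g)\big).\label{eq:t2}
\end{align}
By \eqref{eq:psi} and Lemma \ref{lem:chi},
\[
\nabla f_0=O_\infty(\Pi),\qquad\nabla f_1=O_\infty(\Pi\ka^{7/16}),\qquad\nabla f_2=O_\infty(\Pi\ka^{9/16}).
\]

\textbf{Part 2: Removing the second-order terms.} Let
\[
\tilde A=A-A^1_0-\psi_2\nabla\psi_3,\qquad\tilde m=m-\psi\Div\psi ,
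\]
so that $u=e_1+\curl A^1_0+\nabla\psi_2\times\nabla\psi_3+\curl\tilde A$. By Proposition \ref{prop:A} and Lemma \ref{lem:quad},
\[
\tilde A,\ \tilde m=O_2(1),\qquad\tilde A^\flat,\ \tilde m^\flat=O_2(\ka^{1/32}).
\]
Define
\[
\zeta=-\partial_1^{-1}\curl\tilde A^\sharp,\qquad\beta=-\partial_1^{-1}\Div\tilde m^\sharp,\qquad f_3=\zeta\cdot\nabla f_0+\alpha\beta .
\]
By \eqref{eq:sharp}, $\zeta=O_2(\ka^{-1/4})$ and $\nabla\zeta,\nabla\beta=O_2(\ka^{11/16})$. Hence $\nabla f_3=O_2(\Pi\ka^{11/16})$. We use $\Div\zeta=0$ and the general identity $\curl F\cdot\nabla w=\Div(F\times\nabla w)$ to get
\begin{equation}\label{eq:t3}
\partial_1f_3+\curl\tilde A\cdot\nabla f_0+\alpha\Div\tilde m=\Div\big(\tilde A^\flat\times\nabla f_0+\alpha\zeta\,\partial_1\chi+\alpha\tilde m^\flat\big).
\end{equation}

\textbf{Part 3: The remainder.} Let $f=f_0+f_1+f_2+f_3$. The terms of $u\cdot\nabla f$ that do not occur on the left of \eqref{eq:t1}--\eqref{eq:t3} are $g$, $\curl(A-A^1_0)\cdot\nabla f_1$ and $\curl A\cdot\nabla(f_2+f_3)$. By \eqref{eq:chi},
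\[
g-\Div(\psi g)=\alpha+P^{-1}\Delta f_0-\alpha\Div\big(\psi\Div\psi+P^{-1}\psi\Delta\chi\big).
\]
Adding up, we find that the equation in \eqref{eq:app} holds with
\begin{align*}
r={}&-\nabla(f_1+f_2+f_3)-\alpha\psi\Delta\chi+P\alpha\Big(\tilde m^\flat+(m+\zeta)\partial_1\chi+\tfrac12\psi\,(\psi\cdot\nabla\partial_1\chi)\Big)\\
&+P\Big(\tilde A^\flat\times\nabla f_0+(A-A^1_0)\times\nabla f_1+A\times\nabla(f_2+f_3)\Big).
\end{align*}
In order of appearance, these eight terms are $O_2(\Pi^3\ka^c)$ with
\[
c=\tfrac7{16},\ \tfrac7{16},\ \tfrac1{32},\ \tfrac14,\ \tfrac14,\ \tfrac1{32},\ \tfrac7{16},\ \tfrac1{16}.
\]
This proves \eqref{eq:app}.
\end{proof}

\subsection{Passage to the dispersion tensor}

We first compute the energy of $\chi$.

\begin{lemma}\label{lem:34}
$\E\,\big|\fint_\T|\nabla\chi|^2-\frac34P\big|\ls\Pi^2\ka^{1/8}$.
\end{lemma}

\begin{proof}
\textbf{Part 1: The mean.} Since $\E|\hat N(k)|^2=(1-q)nL^{-3}$, we have $\|\nabla\chi\|_2^2=\sum_{k\ne0}\mu_k$ with
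\[
\mu_k=\frac{6\pi\ka^2(1-q)P^2}{L^3}\,\frac{\vartheta(|k|/s_0)^2\,|k_\perp|^4}{|k|^2(|k|^2+\ka^2)^2(|k|^4+P^2k_1^2)} .
\]
We use \eqref{eq:chis} with $p=2$, where $s^{3/2}$ can be omitted. It shows that the whole sum is $\ls\Pi^2$, and that the frequencies with $|k|/\ka\notin[2/K,K/2]$ contribute $\ls\Pi^2K^{-2}$. Both bounds remain true if $|k_\perp|$ is replaced by $|k|$.

For $|k|/\ka\in[1/K,K]$ the cut-off equals $1$. There the gradient of the summand is at most $C\Pi K^2\ka^{-2}$ times the summand with $|k|$ in place of $|k_\perp|$. The mesh size is $\ls\ka^4$, so replacing the sum by an integral costs $O(\Pi^2K^{-2})$. With $k=\ka\xi$ and $\nu=\ka/P$ we obtain
\[
\|\nabla\chi\|_2^2=\frac{3P}{4\pi^2}\int_{1/K\le|\xi|\le K}\frac{|\xi_\perp|^4}{|\xi|^4(1+|\xi|^2)^2}\,\frac{\nu|\xi|^2}{\nu^2|\xi|^4+\xi_1^2}\,d\xi+O(\Pi^2K^{-2}).
\]
The region $|\xi_1|\ge K^{-3}$ contributes $O(\nu K^8)$ to the integral. In the remaining region $|\xi|=|\xi_\perp|(1+O(K^{-4}))$, and the integral of the last fraction over $\xi_1$ is $\pi+O(K^{-4}+\nu K^5)$. Finally
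\[
\int_{1/K\le|\xi_\perp|\le K}\frac{d\xi_\perp}{(1+|\xi_\perp|^2)^2}=\pi+O(K^{-2}).
\]
Hence $\|\nabla\chi\|_2^2=\frac34P+O(\Pi^2K^{-2})$.

\textbf{Part 2: The variance.} We have $\fint|\nabla\chi|^2=\sum c_{yz}N_yN_z$ with
\[
c_{yz}=\frac1{(1-q)nL^3}\sum_k\mu_ke^{ik\cdot(y-z)} .
\]
The frequencies that occur define distinct characters of $\Lambda$. So \eqref{eq:quad} bounds the variance by a constant times $\sum\mu_k^2+(nL^3)^{-1}(\sum\mu_k)^2$. As $\max\mu_k\ls P^2\ka^{-2}L^{-1}$, this is $\ls\Pi^4\ka^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y$ solve \eqref{eq:cell} and let $f$ be as in Proposition \ref{prop:app}. The difference $Y-f$ is periodic. As the spheres are uniformly separated, it has an extension $Z\in H^1(\T)$ with $\|\nabla Z\|\ls\|\nabla Z\|_{L^2(\Omega)}$. We test \eqref{eq:cell} and \eqref{eq:app} with $Z$ and subtract. The convective term drops out, because $u$ is solenoidal and vanishes on $S$. Thus
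\[
\int_\Omega|\nabla Z|^2=\int_S\nabla f\cdot\nabla Z+\int_\T r\cdot\nabla Z-\frac{P\alpha}{1-\phi_L}\int_\T(\one_S-\phi_L)Z .
\]
Note that $\phi_L\le\pi/48$ and $\E\phi_L=\phi$. The mean of $\one_S$ is $4\Z^3$-periodic and of size $q$, and its fluctuation is $\one_{B_0}*N$. Plancherel's formula therefore gives $\|(-\Delta)^{-1/2}(\one_S-\phi_L)\|_2\ls\ka$. Moreover $\|\one_S\nabla f_0\|_2\le\phi^{1/4}\|\nabla f_0\|_4$. With \eqref{eq:app} we conclude that
\[
\|\one_\Omega\nabla Y-\nabla f_0\|_2\ls\Pi^3\ka^{1/33}.
\]
We insert this into \eqref{eq:D}. Since $\fint_\T|\nabla f_0|^2=1+\alpha^2\fint_\T|\nabla\chi|^2$ and $\E[\phi_L\fint_\T|\nabla f_0|^2]\le\phi^{1/2}\|\nabla f_0\|_4^2$, Lemma \ref{lem:34} yields
\[
\E\,\Big|e\cdot\mathbf De-1-\frac34P\alpha^2\Big|\ls\Pi^6\ka^{1/33}\ls\phi^{\frac1{66}-6\delta}\le\phi^\delta .
\]
As $\mathbf D$ is symmetric, the theorem follows by polarization.
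\end{proof}

\end{document}
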